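# Bounded Expansion Implies Nearly Constant Amortized Time for Fully Dynamic First-Order Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic data structure that maintains any fixed first-order query on an $n$-vertex graph under arbitrary edge insertions and deletions, as long as the graph stays in a class of bounded expansion. It tests whether a given tuple satisfies the query, and it counts the tuples that do. The amortized update time is an elementary function of $\log^* n$, and is therefore $o(\log\log\cdots\log n)$ for any fixed number of logarithms.

In particular, this bound holds for subgraph counting, bounded-distance queries and domination by $k$ vertices, in planar and all other minor-free graph classes.

## 1 Introduction

*Dynamic model checking* is the task of tracking a logical property of a changing graph. Here, an adaptive adversary inserts edges, deletes edges and recolors vertices, and the property is given by a first-order formula.

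For a static graph from a class of *bounded expansion*, Dvořák, Král' and Thomas [8] decide any such property in linear time. These classes include the planar graphs, the graphs of bounded degree, and every class excluding a minor or a topological minor. They also give a structure with constant update time, but it can only insert edges of a sparse graph that is fixed in advance.

Dvořák and Tůma [9] removed this restriction for the problem of counting copies of a $k$-vertex pattern, at an amortized cost of $O(\log^{\binom k2-1}n)$. They left general first-order properties open. Recently, Bosek, Nadara, Pilipczuk and Zych-Pawlewicz [5] extended their approach to domination and independence. We solve the general problem, with an update time far below those known for the special cases (Table 1).

| Problem | Graph class | Previous | Now |
|---|---|---|---|
| distance at most $k$ | planar | $\operatorname{polylog} n$ [15] | tiny |
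| counting $k$-vertex subgraphs | bounded expansion | $O(\log^{\binom k2-1}n)$ [9] | tiny |
| domination by $k$ vertices | bounded expansion | $\operatorname{polylog} n$ [5] | tiny |
| first-order testing and counting | bounded expansion | restricted insertions [8, 18] | tiny |

*Table 1: Amortized update times. "Tiny" is defined below.*

**Dynamic query evaluation** takes constant time per update on structures of bounded degree [4], and has also been studied for low degree [19]. In those settings an update affects only a small ball. In a planar graph, a ball of radius one may contain every vertex.

**Low out-degree orientations** are the usual remedy. For graphs of constant arboricity, Brodal and Fagerberg [6] maintain out-degree $O(1)$ in amortized time $O(\log n)$. Kowalik [14] obtains out-degree $O(\log n)$ in time $O(1)$, and He, Tang and Zeh [11] make both bounds $O(\sqrt{\log n})$.

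**Our results.** Let $\operatorname{tow}(0,x)=x$ and $\operatorname{tow}(h+1,x)=2^{\operatorname{tow}(h,x)}$. Call a quantity *tiny* if it is $O(\operatorname{tow}(h,\log^*n))$ for some constant $h$. A tiny quantity is asymptotically smaller than every fixed iterate of the logarithm.

**Theorem 1.** *Fix a class $\mathcal C$ of bounded expansion and a first-order formula $\varphi(x_1,\dots,x_k)$. There is a deterministic data structure for a vertex-colored graph on $n$ vertices that stays in $\mathcal C$, with the following guarantees. It handles initialization and any $m$ edge insertions, edge deletions and color changes in total time $\mathrm{tiny}\cdot(n+m)$, using space $\mathrm{tiny}\cdot n$. Between updates, it*

1. *tests whether a given tuple satisfies $\varphi$ in tiny worst-case time, and*
2. *returns the number of satisfying tuples (for a sentence, its truth value) in $O(1)$ time.*

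### 1.1 Techniques

We follow the static strategy of eliminating quantifiers, one at a time, in a structure where each vertex has a few pointers [8, 13]. The cost of our elimination is more than exponential in the number of pointers, so out-degree $\sqrt{\log n}$ is too large. Each of its steps also multiplies the update time by the cost of an orientation.

The first challenge is thus to make both the out-degree and the orientation cost tiny. We do this by a different analysis of the algorithm of [6]. An edge is flipped often only if the times at which its ends are processed interleave. We give each vertex a few *meeting times*, so that any two vertices that interleave for long share one. At each meeting time we can then use the sparsity of the graph.

The second challenge is that pointers cannot be composed explicitly. If many vertices point to $z$, then one change at $z$ alters what all of them see. We therefore inspect the surroundings of a vertex in *stages*. Vertices whose inspections have reached the same frontier are handled together, and an orientation decides which frontier vertex comes next.

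The third challenge is that handling vertices together forgets their identities, which are needed to check inequalities. For quantifiers we keep a small representative family. For counting we use inclusion–exclusion.

**Related techniques.** Viewing the algorithm of [6] as a game of vertex resets is due to Kaplan and Solomon [12]. Our meeting times use highest differing bits, as in the stepping-up lemma [10] and deterministic coin tossing [7]. Lemma 17 is a simple variant of stabbing interval chains [2]. Representative families go back to Monien [16], and our way of maintaining them is close to dynamic hitting set kernels [1, 3]. Inclusion–exclusion is used for dynamic subgraph counting in [9].

**Paper outline.** Section 2 fixes terminology and states the orientation theorem, which is proved in Appendix A. Section 3 extends it to tuples. Sections 4 and 5 introduce pointer structures and stages. Sections 6 and 7 prove the two parts of Theorem 1, and Section 8 draws consequences.

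## 2 Preliminaries

We use a word RAM with $\Theta(\log n)$-bit words. The class $\mathcal C$, the formula and the number of colors are fixed. Tiny quantities are closed under any constant number of additions, multiplications and exponentiations.

A *depth-$s$ minor* of $G$ is obtained from a subgraph by contracting disjoint connected subgraphs of radius at most $s$. Let $\nabla_s(G)$ be the largest ratio $|E(H)|/|V(H)|$ over its simple depth-$s$ minors $H$. A class has *bounded expansion* if $\nabla_s$ is bounded on it for each $s$. Our algorithm needs these bounds for finitely many $s$.

The graph $G\bullet K_c$ is obtained by replacing every vertex by a $c$-clique and every edge by a complete bipartite graph.

**Lemma 2** (Nešetřil and Ossona de Mendez [17]). *For every $s$ there is a polynomial $P_s$ such that $\nabla_s(G\bullet K_c)\le P_s(c,\nabla_s(G))$ for all $G$ and $c$.*

**Theorem 3.** *For every $N$ there is a $\gamma=\operatorname{tow}(3,O(\log^*N))$ with the following property. Let $a\ge1$. Suppose an initially edgeless simple graph on $N$ nodes undergoes $m$ edge updates, and every node set $X$ always spans at most $a|X|$ edges. Then we can maintain an orientation with out-degrees at most $4a\gamma^2$ between updates. The total time, and hence the number of edge flips, is $O(\gamma m+a\gamma^2N)$.*

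In Theorem 3, a deleted edge is specified by a pointer. It can be found by scanning the out-edges of its two ends.

## 3 Storing tuples

**Lemma 4.** *Let $a$ and $\ell\ge1$ be tiny, and let $|V|=n$. Suppose an initially empty set $S\subseteq V^\ell$ undergoes $u$ insertions and deletions. Suppose that at each time there is an $a$-degenerate graph on $V$ in which the entries of every tuple form a clique.*

*In total time $\mathrm{tiny}\cdot(n+u)$ we can maintain an* owner position *for every tuple, and report all changes of owner. Each vertex occurs at the owner position of a tiny number of tuples. Listing these tuples, or looking up a given tuple, takes tiny time.*

*Proof.* Let $S_i$ be the set of prefixes of length $i$, kept with reference counts. At most $(a+1)^\ell|X|$ members of $S_i$ have all their entries in a given set $X$. Indeed, in a degeneracy order, every entry is the earliest entry or one of its at most $a$ later neighbors. In particular, $S_i$ needs only $\mathrm{tiny}\cdot n$ identifiers, which we recycle.

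For $i\ge2$, regard $S_i$ as the edge set of a bipartite graph between $S_{i-1}$ and $V$. Any $x$ nodes of this graph involve at most $\ell x$ vertices of $V$, so they span at most $\ell(a+1)^\ell x$ edges. By Theorem 3 we can orient each of these graphs with a tiny out-degree bound $D$. To look up a tuple, find its prefixes in turn by scanning out-edges.

A member of $S_1$ has owner position 1. A member of $S_i$ has owner position $i$ if its edge is directed out of its end in $V$. Otherwise it inherits the owner position of its prefix. By induction a vertex owns at most $(2D)^i$ members of $S_i$, and we find them by following out-edges.

If an update changes the owner of a tuple, then some edge on its new chain of inheritance has been flipped. We find all such tuples by following out-edges from the flipped edges, in tiny time per flip. ∎

## 4 Pointer structures

Add an isolated *root* $o$ to the vertex set $V$.

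A *pointer structure* consists of a tiny number of *pointers* $f:V\to V$ and *fields* $w:V\to\mathbb Z$. One of the pointers is constantly $o$. Some fields are designated as *flags* and take values in $\{0,1\}$. A *change* alters one value of one pointer or field. The *graph* of the structure joins each $v$ to each $f(v)\neq v$.

We maintain pointer structures while the input graph undergoes $m$ updates. Such a structure is *good* if

- it is maintained as a sequence of changes, in total time $\mathrm{tiny}\cdot(n+m)$ and space $\mathrm{tiny}\cdot n$; and
- for each constant $s$, the value $\nabla_s$ of its graph is tiny after every change.

A *term of depth $r$* is a composition of at most $r$ pointers. The *$r$-view graph* joins $t(y)$ and $t'(y)$, when they are distinct, for all $y\in V$ and all terms $t,t'$ of depth $r$. Depth bounds will always be positive constants.

**Lemma 5.** *For a good structure and constants $r,s$, the $r$-view graph has tiny $\nabla_s$. In particular, it has tiny degeneracy.*

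*Proof.* Let $H$ be the graph of the structure, and let $c$ be the tiny number of terms of depth $r$. Write the vertices of $H\bullet K_c$ as pairs $(y,t)$, and put $B_z=\{(y,t):t(y)=z\}$. These sets are disjoint.

If $t=t'\circ f$, then $(y,t)$ is adjacent to $(f(y),t')$, which lies in the same set. So $B_z$ has radius at most $r$ around $(z,\mathrm{id})$. Moreover, any two pairs $(y,t)$ and $(y,t')$ are adjacent.

Hence the $r$-view graph is a depth-$r$ minor of $H\bullet K_c$. Its $\nabla_s$ is at most $\nabla_{2rs+r+s}(H\bullet K_c)$, which is tiny by Lemma 2. ∎

A *local formula of depth $r$* is a Boolean combination, of tiny size, of atoms $t(x_i)=t'(x_j)$ and $w(t(x_i))=1$. Here $t,t'$ have depth $r$ and $w$ is a flag. It can be evaluated on a given tuple in tiny time.

**Lemma 6.** *There is a good structure in which adjacency, the colors and being the root are expressed by local formulas.*

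*Proof.* Orient the input graph by Theorem 3, inserting its $O(n)$ initial edges one by one. Store the out-neighbors of $v$ as $f_1(v),\dots,f_D(v)$, with unused pointers set to $o$, and store the colors as flags. After an update, first clear the outdated pointers and then set the new ones. The graph of the structure is then always a subgraph of a member of $\mathcal C$ with one universal vertex added. ∎

## 5 Matching patterns in stages

A *pattern of depth $r$* is a tiny directed multigraph $\Pi$ whose arcs are labelled by pointers. Its vertices are called *positions*. It has a *source* $s$ from which every position is reachable by a path of length at most $r$. A map $g$ from positions to $V$ *respects* an arc $p\xrightarrow{f}p'$ if $f(g(p))=g(p')$.

A *stage* is a set $E$ of positions that no arc enters from outside. It is *proper* if it omits some position. Its *frontier* $\partial E$ is the set of out-neighbors of $E$ outside $E$, except that $\partial\emptyset=\{s\}$. Every nonempty stage contains $s$, and every proper stage has a nonempty frontier.

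A *match* of $E$ is a map $g:E\cup\partial E\to V$ that respects all arcs with tail in $E$. Its *key* is $g|_{\partial E}$. A match of the set of all positions is *full*. Every value of a match is $t(g(s))$ for a term $t$ of depth $r+1$. Thus:

> (∗) The image of a match is a clique of the $(r+1)$-view graph.

For each proper stage $E$ we will store a set of keys using Lemma 4. Consider a stored key $\kappa$ with owner position $p$.

- Its *next stage* $E'$ consists of $E$ and all positions from which $p$ is reachable, including $p$.
- Its *extension* is a map $\eta:(E'\setminus E)\cup\partial E'\to V$ that agrees with $\kappa$ and respects all arcs with tail in $E'\setminus E$.
- If the extension exists, we say that $\kappa$ *reads* the vertices of $\eta(E'\setminus E)$.

There is at most one extension, and we find it in tiny time by following pointers from $\kappa$. Its union with any match of $E$ with key $\kappa$ is a match of $E'$.

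**Lemma 7.** *Each vertex $z$ is read by a tiny number of stored keys, and these can be listed in tiny time.*

*Proof.* Suppose $\eta(p')=z$ with $p'\in E'\setminus E$. There is a path from $p'$ to the owner position $p$, and every such path stays in $E'\setminus E$. Applying the labels of the path to $z$ therefore gives $\kappa(p)$. So for each $E$, $p'$ and $p$, we follow one fixed simple path and inspect the keys owned by the vertex we reach. ∎

We now describe the computation that both parts of Theorem 1 use. A *pipeline* for $\Pi$ has a multiset of *items* at each proper stage. Each item carries the key of some match. Stage $\emptyset$ has one permanent item with key $s\mapsto v$ for every $v\in V$. The stored keys are those carried by items. Each has a *summary* of tiny size, maintained from its items.

A key without an extension has no output. Any other key has an *output*, computed in tiny time from the key, its summary, its next stage $E'$, its extension $\eta$, and the fields of the vertices it reads. The output consists of a tiny number of

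- items for stage $E'$ with key $\eta|_{\partial E'}$, provided $E'$ is proper; and
- *records*, each deposited at a vertex $z$ that the key reads.

The items at nonempty stages are exactly those in the current outputs. A record is a tiny list of integers and vertices. We require each of these vertices to lie, together with $z$, in the image of some match.

By Lemma 7, a vertex holds a tiny number of records. We keep them in *slots*, which are new pointers and fields. An empty slot has pointers $o$ and fields $0$.

**Lemma 8.** *Consider a tiny number of pipelines of constant depth $r$ over one good structure. Suppose that at each stage, the summaries can be maintained over $u$ item changes in total time $\mathrm{tiny}\cdot(n+u)$ and space $\mathrm{tiny}\cdot n$. Then the structure extended by all the slots is good.*

*Proof.* Every key remembers its last output. Consider a change at a vertex $z$. Using Lemma 7, mark the keys that read $z$ just before the change, and those that read it just after. For an unmarked key, the change affects neither the existence nor the value of its extension, nor any field that it reads.

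Process the stages in order of increasing size. At each stage, first apply the pending item changes. Then withdraw the outputs of deleted keys. Finally, recompute the output of every key that is marked, is new, or has a different summary or owner. Items go only to larger stages, so this restores the pipeline. Initialization is done in the same way.

During this process, every stored key belongs to a match either before or after the change. By (∗), its entries form a clique in the union of two view graphs. This union has tiny degeneracy by Lemma 5. So Lemma 4 applies, and there are $\mathrm{tiny}\cdot n$ keys and items.

Suppose the underlying structure undergoes $u$ changes in total. There is a tiny $\tau$ such that the total work at a stage is at most $\tau$ times the sum of $n$, $u$ and the total work at earlier stages. With $\sigma$ stages, the work is at most $(\tau+1)^\sigma(n+u)$. Since $\sigma$ is tiny, this is $\mathrm{tiny}\cdot(n+u)$.

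We present the result as a sequence of changes in the following order: clear the outdated slots, make the change at $z$, and fill the new slots. By (∗), every intermediate graph is contained in the old or in the new $(r+1)$-view graph. Lemma 5 completes the proof. ∎

## 6 Eliminating a quantifier

### 6.1 Representative matches

A match $g$ of $E$ *avoids* a set $Y\subseteq V$ if $g(E)\cap Y=\emptyset$.

**Lemma 9.** *Let $q$ be tiny, and suppose the items at a proper stage $E$ are matches. Within the bounds required by Lemma 8, we can maintain as the summary of each key a tiny subfamily of its items, with the following property. For every $Y$ with $|Y|\le q$, if some item of the key avoids $Y$, then some member of its summary does.*

*Proof.* Let $b$ be the number of positions, and let $c_i=(qb+1)^i$. Pass the items through a sequence of filters, one for each $J\subseteq E$, in order of non-increasing $|J|$. Filter $J$ groups its input by the restriction to $J\cup\partial E$. From each group it passes $c_{|E\setminus J|}$ members, or all members if there are fewer. The last filter has $J=\emptyset$, so it leaves at most $c_b$ items per key. These form the summary.

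Suppose $g$ avoids $Y$ and is stopped by filter $J$, and let $i=|E\setminus J|$. Then $c_i$ members of its group pass. If $i=0$, they are copies of $g$. Otherwise, fix $p\in E\setminus J$ and $v\in Y$. At most $c_{i-1}$ of them map $p$ to $v$, because all have passed filter $J\cup\{p\}$. They agree with $g$ on $J$, so at most $qb\,c_{i-1}<c_i$ of them fail to avoid $Y$. Thus every filter preserves the stated property.

Each filter finds its groups with its own instance of Lemma 4. That lemma applies by (∗), as in the proof of Lemma 8. A group keeps one list of passed members and one of stopped members. One change of the input then causes at most two changes of the output. There are at most $2^b$ filters, so the total overhead is tiny. ∎

### 6.2 Witnesses

**Lemma 10.** *Let $\psi(\bar x,y)$ be a local formula of depth $r$ over a good structure, with $\bar x$ nonempty. In some good extension of the structure, $\exists y\,\psi(\bar x,y)$ is equivalent to a local formula of depth $2r+1$.*

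*Proof.* Let $b$ be the number of terms of depth $r$, and let $q=(|\bar x|+1)b$. We run one pipeline for every pattern of depth $r$ with at most $b$ positions, without repeated arcs of the same label, and with every assignment of flag values to its positions. Their number is tiny. Call a match of $E$ *exact* if it is injective and has the assigned flag values on $E$.

Items are exact matches, and summaries are given by Lemma 9. Consider a key with next stage $E'$ whose extension $\eta$ has the assigned flag values on $E'\setminus E$. For each $g$ in its summary, it outputs

- the item $g\cup\eta$, if this map is injective and $E'$ is proper; and
- a record containing $g(s)$ at every vertex that it reads.

Other keys output nothing. By Lemma 8, the extended structure is good. Let $W(z)$ be the set of vertices recorded at $z$.

Fix $\bar a$, and let $Z$ be the set of values $t(a_i)$ over all terms of depth $r$. We claim that if $\psi(\bar a,y)$ holds for some $y$, then it holds for some $y'\in W(z)$ with $z\in Z$.

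Consider the pattern $\Pi$ whose positions are the vertices $t(y)$ for $t$ of depth $r$, with their actual flags. Its source is $y$, and its arcs are $t(y)\xrightarrow{f}f(t(y))$ for $t$ of depth $r-1$. An isomorphic pattern has a pipeline, and we identify the two. Let $h$ be the full exact match given by inclusion. For a stage $E$, put
$$Y_E=(Z\cup h(\Pi))\setminus h(E),$$
so that $|Y_E|\le q$.

We construct stages $\emptyset=E_0\subsetneq E_1\subsetneq\cdots$, ending with the set of all positions. For each proper $E_i$, the key $h|_{\partial E_i}$ will be stored, and its summary will contain a match $g_i$ that avoids $Y_{E_i}$. This holds for $i=0$.

Given $E_i$, let $E_{i+1}$ be the next stage of that key. Its extension $\eta$ is a restriction of $h$. The map $g_i\cup\eta$ is injective, because $g_i$ avoids $h(\Pi\setminus E_i)$. It also avoids $Y_{E_{i+1}}$. So if $E_{i+1}$ is proper, this map is an item there, and Lemma 9 provides $g_{i+1}$.

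The root lies in both $Z$ and $h(\Pi)$. Hence there is a first $i$ such that $h(E_{i+1})$ contains some $z\in Z$. The key $h|_{\partial E_i}$ reads $z$, so $y'=g_i(s)$ belongs to $W(z)$.

Let $h'$ equal $g_i$ on $E_i$ and $h$ elsewhere. No arc enters $E_i$, the two maps agree on $\partial E_i$, and $g_i$ avoids $Y_{E_i}$. Therefore $h'$ is a full exact match with $h'(s)=y'$. Consequently the terms of $y$ and of $y'$ have the same flags and satisfy the same equalities among themselves. Furthermore, both $h(E_i)$ and $h'(E_i)$ are disjoint from $Z$, and the maps agree outside $E_i$. So these terms also satisfy the same equalities with the terms of $\bar a$. Thus $\psi(\bar a,y')$ holds, proving the claim.

It follows that $\exists y\,\psi(\bar x,y)$ is equivalent to the disjunction of $\psi(\bar x,f(t(x_i)))$ over all $i$, all old terms $t$ of depth $r$, and all slot pointers $f$. ∎

**Theorem 11** (first part of Theorem 1). *For every first-order formula $\varphi$ there is a good structure in which, between updates, $\varphi$ is equivalent to a local formula.*

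*Proof.* Put $\varphi$ in prenex form, restrict its variables to non-root vertices, and add a dummy free variable $x_0$, to be set to $o$. By Lemma 6, the quantifier-free part is local. Local formulas are closed under negation, so Lemma 10 removes the quantifiers from the inside out. It is applied a constant number of times. Hence depths stay constant and the other bounds stay tiny. ∎

## 7 Counting the answers

A *monomial of depth $r$* is a product of a tiny number of indicators $[t(x_i)=t'(x_j)]$ and field values $w(t(x_i))$, with terms of depth $r$.

**Lemma 12.** *Consider a tiny number of monomials $\mu(\bar x,y)$ of depth $r$ over a good structure, with $\bar x$ nonempty. In some good extension, each sum $\sum_{y\in V}\mu(\bar x,y)$ equals a sum of a tiny number of monomials of depth $2r+1$. Here arithmetic operations are counted at unit cost.*

*Proof.* We build one pipeline for each $\mu$. Take the terms of depth $r$, and identify $t$ with $t'$ whenever $\mu$ has the factor $[t(y)=t'(y)]$. The resulting classes are the positions. The source is $[\mathrm{id}]$, and the arcs are $[t]\xrightarrow{f}[f\circ t]$ for $t$ of depth $r-1$. Full matches correspond bijectively to the vertices $y$ that satisfy these equalities.

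For a position $p$, let $\omega_p(v)$ be the product of $w(v)$ over the factors $w(t(y))$ with $t\in p$. A factor $[t(y)=t'(x_i)]$ *pins* the position $[t]$ to $t'(x_i)$. We may assume that some position is pinned, by adding the true equality between the root pointers of $y$ and $x_1$.

We use only stages without pinned positions. An item carries an integer, which is 1 at stage $\emptyset$. The summary $\operatorname{val}(\kappa)$ is the sum of the integers on the items of $\kappa$. A key $\kappa$ at stage $E$, with next stage $E'$ and extension $\eta$, has the following output.

- If $E'$ has no pinned position, it outputs one item, with the integer $\operatorname{val}(\kappa)\prod_{p\in E'\setminus E}\omega_p(\eta(p))$.
- Otherwise, let $p^*$ be the first pinned position of $E'$ in a fixed order. The key deposits the record $(\kappa,\operatorname{val}(\kappa))$ at $\eta(p^*)$, in a slot reserved for the pair $(E,p^*)$.

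By Lemma 8, the extended structure is good.

Starting from $s\mapsto y$, repeatedly extend the current match by the extension of its key. Stop when there is no extension, or when the next stage has a pinned position. Call the resulting sequence of matches the *run* of $y$. By induction on the stage, $\operatorname{val}(\kappa)$ is the sum of $\prod_{p\in E}\omega_p(g(p))$ over all matches $g$ of $E$ that have key $\kappa$ and occur in a run.

For a full match $h$, the run of $h(s)$ ends at a unique stage $E$, and its last key is recorded at $h(p^*)$. Conversely, take a recorded key $\kappa$ and a match counted in $\operatorname{val}(\kappa)$. Take also a map on $\Pi\setminus E$ that extends $\kappa$ and respects the arcs there. Their union is a full match whose run ends with $\kappa$. So grouping the full matches by their records counts each exactly once.

For each pinned position $p^*$, fix one of its pins $t'(x_i)$. If a full match satisfies the pins and its record is of type $(E,p^*)$, then that record lies at $z=t'(x_i)$. Fix a slot of this type at $z$. Its pointers give the values on $\partial E$. Every other position outside $E$ is reached from $\partial E$ by at most $r$ arcs outside $E$. So the only possible value of each position $p\notin E$ is given by a term $t_p(x_i)$ of depth $2r+1$.

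The contribution of this slot to $\sum_y\mu$ is therefore the product of

- the integer in the slot;
- the factors of $\mu$ that do not involve $y$;
- the weights $\omega_p(t_p(x_i))$ for $p\notin E$; and
- the indicators that the values $t_p(x_i)$ respect all arcs outside $E$ and all pins.

This is a monomial, and it vanishes when the slot is empty. Summing over all slots proves the lemma. ∎

**Theorem 13** (second part of Theorem 1). *The number of tuples satisfying $\varphi$ can be maintained in total time $\mathrm{tiny}\cdot(n+m)$ and space $\mathrm{tiny}\cdot n$.*

*Proof.* Take the local formula of Theorem 11. Write conjunction as a product and negation as subtraction from 1, and expand. This expresses its indicator as a combination of a tiny number of monomials with tiny integer coefficients. Apply Lemma 12 to sum out $x_k,\dots,x_1$. After each update, evaluate the remaining expression at $x_0=o$ and store the result.

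It remains to bound the integers. Initially all fields are flags. A new field is a sum over at most $|V|$ runs of a product of old fields, and it replaces those factors in the monomial. By induction, after $j$ summations the fields of each monomial have upper bounds, all at least 1, whose product is at most $|V|^j$. So all numbers fit in $O(1)$ words. ∎

## 8 Conclusion and implications

The problems in the first three rows of Table 1 are first-order for fixed $k$. So are induced subgraph counting and, for fixed $k$ and $r$, distance-$r$ domination and independence. Theorem 1 applies to all of them. The proof gives two further extensions.

**Implications for databases.**

**Corollary 14.** *Theorem 1 holds for relational structures of a fixed signature under tuple insertions and deletions, provided the Gaifman graph stays in a class of bounded expansion.*

*Proof.* Store each relation by Lemma 4, and write every tuple in a flagged slot of its owner. The new pointers follow edges of the Gaifman graph, and membership in a relation becomes a local formula. This replaces Lemma 6. ∎

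**Implications for modular counting.**

**Corollary 15.** *Theorem 1 holds for first-order logic with quantifiers that count modulo fixed integers.*

*Proof.* To eliminate such a quantifier, expand the local formula into monomials and apply Lemma 12. Add flags for the residues of the new fields. The residue of the sum is then determined by a local formula. ∎

Our update bounds are amortized, and the height of the tower depends on the formula. We have not tried to optimize the dependence on $\log^*n$, and we prove no lower bound.

## Appendix A: Orientations with few flips

We prove Theorem 3. Let $T_i=\operatorname{tow}(i,1)$, and let $c=\log^*N+O(1)$ be least with $T_c>N$. Two sets of integers *alternate $L$ times* in an interval $I$ if $I$ contains $x_1<\dots<x_L$ belonging alternately to the two sets, starting with either.

### A.1 Meeting times

**Lemma 16.** *Every $A\subseteq[0,T_c)$ can be assigned a set $M(A)$ of at most $(3|A|)^c$ integers with the following property. If $A$ and $B$ alternate $2^{c+2}$ times in $I$, then $M(A)\cap M(B)\cap I\ne\emptyset$.*

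*Proof.* Let $\delta(x,y)$ be the highest bit in which $x$ and $y$ differ, counting from 0. For $x<y<z$ we have
$$\delta(x,y)\ne\delta(y,z)\qquad\text{and}\qquad\delta(x,z)=\max\{\delta(x,y),\delta(y,z)\}.$$
Let $\Delta(A)=\{\delta(x,y):x,y\in A,\ x\ne y\}$. By the second identity, $|\Delta(A)|<|A|$ for nonempty $A$.

Let $\operatorname{lo}_e(x)$ and $\operatorname{hi}_e(x)$ be $x$ with its $e$ lowest bits set to 0 and to 1, respectively. Define $M(\emptyset)=\emptyset$ and
$$M(A)=A\cup\{\operatorname{lo}_e(x),\operatorname{hi}_e(x):x\in A,\ e\in M(\Delta(A))\}.$$
If $A\subseteq[0,T_i)$ with $i\geq1$, then $\Delta(A)\subseteq[0,T_{i-1})$. Induction gives $|M(A)|\le(3|A|)^i$.

We show by induction that $L_i=2^{i+2}-2$ alternations suffice for subsets of $[0,T_i)$. For $i=0$ this is vacuous. For $i\ge1$, let $x_1<\dots<x_L$ alternate, where $L=L_i=2L_{i-1}+2$. Put $\delta_j=\delta(x_j,x_{j+1})$.

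Suppose first that $\delta_{j-1}<\delta_j>\delta_{j+1}$ for some $j$. Then $e=\delta_j$ equals both $\delta(x_{j-1},x_{j+1})$ and $\delta(x_j,x_{j+2})$, so it lies in $\Delta(A)\cap\Delta(B)$. The number $\operatorname{lo}_e(x_{j+1})=\operatorname{lo}_e(x_{j+2})$ lies in $(x_j,x_{j+1}]$ and belongs to both $M(A)$ and $M(B)$.

Otherwise the sequence $(\delta_j)$ first decreases and then increases. It then has a strictly monotone stretch $\delta_p,\dots,\delta_q$ with $q-p\ge L_{i-1}$.

If the stretch decreases, then $\delta_j=\delta(x_j,x_{j+2})$ for $p\le j<q$. These values belong alternately to $\Delta(A)$ and $\Delta(B)$. By induction there is an $e\in M(\Delta(A))\cap M(\Delta(B))$ with $\delta_q<e\le\delta_p$. So $\operatorname{lo}_e(x_q)=\operatorname{lo}_e(x_{q+1})$ belongs to $M(A)\cap M(B)$. It lies in $(x_p,x_q]$, because $\delta(x_p,x_q)=\delta_p\ge e$.

If the stretch increases, then $\delta_j=\delta(x_{j-1},x_{j+1})$ for $p<j\le q$. In the same way we obtain a common $e$ with $\delta_p<e\le\delta_q$. Now $\operatorname{hi}_e(x_p)=\operatorname{hi}_e(x_{p+1})$ belongs to $M(A)\cap M(B)$ and lies in $[x_p,x_{q+1})$. ∎

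### A.2 Thinning a long sequence

The size bound in Lemma 16 is far from linear. We therefore apply the lemma to many short subsequences, using the longer ones more rarely. Let $\Psi(j)=2^{2j(c+1)+1}$.

**Lemma 17.** *Every $P\subseteq[0,N)$ has a family $\mathcal A(P)$ of subsets such that*
$$\sum_{A\in\mathcal A(P)}|M(A)|\le2^{O(c^2)}|P|$$
*and the following holds for every set $Y$ and every $j\ge1$. If $P$ and $Y$ alternate $\Psi(j)$ times in $I$, then some $A\in\mathcal A(P)$ and $Y$ alternate $j$ times in $I$.*

*Proof.* Write $P=\{p_0<p_1<\cdots\}$. A dyadic interval of indices $J=[i2^e,(i+1)2^e)$, with $e\ge1$, has *height* $e$ and *middle* $i2^e+2^{e-1}$. It is *active* if its middle is less than $|P|$. At most $2^{1-e}|P|$ intervals of height $e$ are active.

For an active $J$ of height $e$, let $A_J$ consist of the elements of $P$ indexed by the middles of the active intervals $J'\supseteq J$ of height at most $4^{\sqrt e}$. Let $\mathcal A(P)$ be the family of these sets. Since $|A_J|\le4^{\sqrt e}$ and $2c\sqrt e\le e/2+2c^2$,
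$$\sum_J|M(A_J)|\le|P|\sum_{e\ge1}2^{1-e}\,3^c\,2^{2c\sqrt e}=2^{O(c^2)}|P|.$$

Now take an alternating sequence of length $\Psi(j)$, and mark its $2^{2j(c+1)}$ elements from $P$. A *gap* is an interval $(q,q']$ between consecutive marked elements. Each gap has an element of $Y$ in its interior.

Call $J$ *branching* if both of its halves contain the index of a marked element. Such a $J$ is active, and its middle indexes an element of some gap $(q,q']$. Since $J$ is the smallest dyadic interval containing the indices of $q$ and $q'$, different branching intervals give different gaps.

Start from a dyadic interval containing all indices, and repeatedly descend into a half containing at least half of the remaining marks. We meet at least $2j(c+1)$ branching intervals. Call them $J_1\subset J_2\subset\cdots$, with heights $1\le e_1<e_2<\cdots\le N$.

Suppose $e_{i+2j}>4^{\sqrt{e_i}}$ for all $i$ for which $e_{i+2j}$ is defined. Then $\sqrt{e_{1+2jt}}\ge T_t$ for $t=0,\dots,c$, which contradicts $T_c>N$. So some $A_{J_i}$ has elements in $2j+1$ different gaps. Choose one element from every second of these gaps. Between consecutive chosen elements lies a whole gap, and hence an element of $Y$. This gives the required alternation. ∎

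### A.3 Counting flips

*Proof of Theorem 3.* For $P\subseteq[0,N)$, let $M^*(P)=\bigcup_{A\in\mathcal A(P)}M(A)$. Choose an integer $\gamma=\operatorname{tow}(3,O(c))$ such that $\gamma\ge\Psi(\Psi(2^{c+2}))$ and $|M^*(P)|\le\gamma|P|$ for all $P$.

Suppose $P$ and $P'$ alternate $\gamma$ times in $I$. Apply Lemma 17 to $P$, then to $P'$, and finish with Lemma 16. This shows
$$M^*(P)\cap M^*(P')\cap I\ne\emptyset.\tag{1}$$

Let $D=4a\gamma^2$, and run the algorithm of Brodal and Fagerberg [6]. It orients a new edge arbitrarily. While some node has out-degree above $D$, it *resets* that node by flipping all its out-edges. With linked lists, the time is linear in $N$ plus the number of updates and flips.

Cut the execution into *epochs* of $N$ resets, of which the last may be incomplete. Consider an epoch with $m'$ insertions and $F$ flips. Number its resets from 0, and let $P_v$ be the set of resets of node $v$. For each reset $z$, put $X_z=\{v:z\in M^*(P_v)\}$. Then $\sum_z|X_z|\le\gamma N$.

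Treat a reinserted edge as a new edge, so that at most $aN+m'$ edges exist during the epoch. The flips of an edge $uv$ happen alternately at resets of $u$ and of $v$. Cut them into consecutive blocks of $\gamma$ flips, leaving fewer than $\gamma$ over.

By (1), the time span of each block contains a reset $z$ with $u,v\in X_z$, and the edge is present at that reset. Different blocks of the same edge give different $z$. At reset $z$, the set $X_z$ spans at most $a|X_z|$ edges. Hence there are at most $a\gamma N$ blocks, and
$$F\le\gamma\,(a\gamma N+aN+m')\le2a\gamma^2N+\gamma m'.$$

In a complete epoch, $F>DN=4a\gamma^2N$, and therefore $F\le2\gamma m'$. In particular, every complete epoch contains an insertion, so every update terminates. Summing over the epochs gives at most $2\gamma m+2a\gamma^2N$ flips. ∎
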